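\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Multilevel Substructuring and Nonuniqueness for\\ Elliptic Systems on Chord-Arc Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Dirichlet problem for the Laplace equation is solvable in $L^{p}$, for some finite $p$, on every chord-arc domain. We show that this theorem has no counterpart for the systems of elasticity and viscous flow. For the Stokes system and for each Lam\'{e} system other than the Laplacian, in every dimension $d\geq3$, we construct a bi-Lipschitz image of a ball and a nonzero solution in it that is H\"{o}lder continuous up to the boundary and vanishes there. Thus the classical Dirichlet problem lacks uniqueness, and the Agmon--Miranda maximum principle fails. On the same domain, the $L^{p}$ estimate for variational solutions fails for every $p$. A self-adjoint strongly elliptic system with constant coefficients admits such a domain exactly when it does not decouple into scalar equations. The construction resembles the recursion of the Multilevel BDDC method. A two-level correction reduces the value on a substructure by a fixed factor, and it leaves a problem of the same form on the next level.
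\end{abstract}

\section{Introduction}

The $L^{p}$ theory of the Dirichlet problem on rough domains begins with the theorem of Dahlberg~\cite{Dahlberg} for the Laplacian on Lipschitz domains. David and Jerison~\cite{DJ} and Semmes~\cite{Semmes} proved solvability for some finite $p$ on every chord-arc domain, that is, on every nontangentially accessible domain with Ahlfors regular boundary. A geometric characterization of solvability was later obtained by Azzam et al.~\cite{AHMMT}. These results rely on the positivity of harmonic measure, which has no analogue for systems. On Lipschitz domains, Rellich identities give solvability for $p$ near $2$. This was shown by Dahlberg, Kenig, and Verchota~\cite{DKV} for the Lam\'{e} system, by Fabes, Kenig, and Verchota~\cite{FKV} for the Stokes system, and by Gao~\cite{Gao} for symmetric systems; see Shen~\cite{Shen06} for a wider range of $p$. The case $p=\infty$ is the Agmon--Miranda maximum principle $\sup_{\Omega}|u|\leq C\sup_{\partial\Omega}|u|$. On three-dimensional Lipschitz domains, it was proved by Dahlberg and Kenig~\cite{DK} for the Lam\'{e} system and by Shen~\cite{Shen95} for the Stokes system. Outside the Lipschitz class, there are results for polyhedra~\cite{MR} and for chord-arc domains whose normal has small mean oscillation~\cite{HMT,MMMMM}. To our knowledge, it has remained open whether these systems are solvable for some $p$ on a general chord-arc domain, and even whether a continuous solution is determined there by its boundary values.

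The earlier counterexamples that we know do not decide these questions. The example of nonuniqueness by Bitsadze~\cite{Bitsadze} concerns a system that is not strongly elliptic. The examples of Maz'ya, Nazarov, and Plamenevskii~\cite{MNP} for complex coefficients, and of Pipher and Verchota~\cite{PV} for the biharmonic equation, are solutions with a point singularity in high dimensions, and they obstruct estimates for large $p$. The results of Kresin and Maz'ya~\cite{KM} show that coupled systems do not satisfy the maximum principle with $C=1$, but they leave room for a larger constant.

Here we answer both questions in the negative in all dimensions $d\geq3$. The domain is the image of a ball under a bi-Lipschitz homeomorphism of $\R^{d}$, so it is a chord-arc domain, and its boundary is smooth outside a Cantor set. It carries a nonzero H\"{o}lder continuous solution with zero boundary values (Theorem~\ref{thm:main}). Moreover, variational solutions with uniformly bounded smooth data are not uniformly bounded on compact subsets (Theorem~\ref{thm:Lp}). For self-adjoint systems, we determine exactly when such a domain exists (Corollary~\ref{cor:dichotomy}). The result is about classical solutions. Uniqueness for the Stokes system in the energy class is a different question, cf.~\cite{DW}.

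The structure of the proof resembles that of the Multispace and Multilevel BDDC methods of Mandel, Soused\'{\i}k, and Dohrmann~\cite{MSD}. There, a substructure is represented by a few coarse degrees of freedom, the resulting problem has the form of the original one, and the factors incurred on the levels of the recursion multiply. Corrections are computed in a larger space, in which some constraints are dropped, and then mapped back by projections. We run such a recursion toward the small scales, and we use the coupling between the equations to make the factor per level less than one. The dropped constraint is the boundary condition on thin stalks that join the substructures. No theorem from~\cite{MSD} is needed. Three devices are borrowed. Successive corrections that shrink the boundary values of a vector field go back to Wolff~\cite{Wolff} and Bourgain and Wolff~\cite{BW}. Replacing a body by many small ones is familiar from the crushed ice problem~\cite{RT}. Self-similar gluing of homeomorphisms is as in Gehring and V\"{a}is\"{a}l\"{a}~\cite{GV}.

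Sec.~\ref{sec:setting} fixes the notation and the assumption on the system. The two-level correction is found in Sec.~\ref{sec:two-level}, and Sec.~\ref{sec:hierarchy} transfers it to a hierarchy of substructures. Sec.~\ref{sec:multilevel} contains the multilevel algorithm and its bound. The domain is built in Sec.~\ref{sec:domain}, and the main theorems are proved in Sec.~\ref{sec:main}. Particular systems are treated in Sec.~\ref{sec:examples}.

\section{Problem Setting}
\label{sec:setting}

Let $d\geq3$, and let $B_{\rho}\subset\R^{d}$ be the open ball with center $0$ and radius $\rho$. Fields take values in $\C^{m}$, and $e^{\ast}$ is the conjugate transpose of $e$. Given constant $m\times m$ matrices $A_{jk}$, put
\[
a(u,v)=\sum_{j,k}\int(\partial_{j}v)^{\ast}A_{jk}\,\partial_{k}u\,dx,\qquad L(\xi)=\sum_{j,k}A_{jk}\xi_{j}\xi_{k}.
\]
We treat two cases together.
\begin{description}
\item[(E)] \emph{Strongly elliptic systems.} There is $c>0$ with $\re e^{\ast}L(\xi)e\geq c|\xi|^{2}|e|^{2}$ for all $\xi\in\R^{d}$, $e\in\C^{m}$. Every field is called admissible.
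\item[(S)] \emph{The Stokes system.} Here $m=d$ and $A_{jk}=\delta_{jk}I$. A field is called admissible if its divergence is zero.
\end{description}
In both cases, $\re a(u,u)\geq c\|\nabla u\|_{L^{2}}^{2}$ for all $u\in H^{1}(\R^{d})$.

For an open set $G$, let $\D(G)$ and $V(G)$ be the spaces of admissible fields in $C_{c}^{\infty}(G)$ and $H_{0}^{1}(G)$, respectively, extended by zero. A \emph{solution} in $G$ is an admissible $u\in H_{\rm loc}^{1}(G)$ such that $a(u,\varphi)=0$ for all $\varphi\in\D(G)$. Solutions are real analytic. If $\Omega$ is bounded and $f\in\D(\R^{d})$, the \emph{variational solution} with boundary values $f$ is
\begin{equation}
u_{f}\in f+V(\Omega):\quad a(u_{f},\varphi)=0,\quad\forall\varphi\in V(\Omega).
\label{eq:variational}
\end{equation}

The fundamental matrix $\Phi$ has the Fourier transform $L(\xi)^{-1}$ in case (E), and $|\xi|^{-2}(I-\xi\xi^{\ast}/|\xi|^{2})$ in case (S). It is even, homogeneous of degree $2-d$, and smooth away from $0$. Distributions will act antilinearly on test fields. If $\nu\in H^{-1}(\R^{d})$ has compact support, then $\Phi\ast\nu\in H_{\rm loc}^{1}$ is admissible and $a(\Phi\ast\nu,\varphi)=\nu(\varphi)$ for all $\varphi\in\D(\R^{d})$. The \emph{resultant} $F(\nu)\in\C^{m}$ is defined by $e^{\ast}F(\nu)=\nu(e)$ for constant $e$. If $F(\nu)=0$, then $\nabla^{k}(\Phi\ast\nu)=O(|x|^{1-d-k})$ at infinity.

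Let $\Phi_{0}$ be the mean of $\Phi$ over the unit sphere. Averaging over rotations commutes with the Fourier transform, so $\Phi_{0}$ is a positive multiple of the spherical mean of $\widehat{\Phi}$. Hence
\begin{equation}
\re e^{\ast}\Phi_{0}e>0,\quad\forall e\neq0.
\label{eq:mean-positive}
\end{equation}
The following assumption says that the equations are coupled. It is verified for the Lam\'{e} and Stokes systems in Sec.~\ref{sec:examples}, and it is in force until then.

\begin{assumption}
\label{assum:coupled}
There is no vector $e\neq0$ such that $e^{\ast}\Phi(x)$ is a real multiple of $e^{\ast}\Phi_{0}$ for every $x\neq0$.
\end{assumption}

We use the following known facts.
\begin{description}
\item[(R)] Let $G^{\prime}\Subset G$, and let the domain $\Omega$ have smooth boundary in $G$. If $u\in H^{1}(G)$ vanishes outside $\Omega$ and is a solution in $G\cap\Omega$, then $\|u\|_{C^{2}(G^{\prime}\cap\Omega)}\leq C\|u\|_{H^{1}(G)}$. If $G\subset\Omega$, the $L^{2}(G)$ norm suffices on the right. In a ball, the Dirichlet problem with smooth data, of zero flux in case (S), has a smooth solution whose $C^{1}$ norm is bounded by a multiple of the $C^{2}$ norm of the data. See \cite{ADN} and \cite[Ch.~IV]{Galdi}.
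\item[(P)] In case (S), a distribution that vanishes on $\D(G)$ is a gradient. If $G$ is a bounded Lipschitz domain, then $\D(G)$ is dense in $V(G)$, and a distribution with gradient in $H^{-1}(G)$ belongs to $L^{2}(G)$. See \cite[Ch.~I]{Temam}.
\item[(J)] If $G$ is a bounded John domain and $g\in L^{2}(G)$ has mean zero, then $g=\dv z$ for some $z\in H_{0}^{1}(G)$ with $\|\nabla z\|_{L^{2}}\leq C\|g\|_{L^{2}}$. The field $z$ is linear in $g$, and $C$ depends only on $d$ and the John constant~\cite{ADM}.
\end{description}

Fact (J) allows us to cut off admissible fields. Let $u$ be admissible in a ball and of class $H^{1}$ in a concentric shell $A$ inside it. Let $\chi$ be a smooth radial function whose gradient is supported in $A$. In case (S), $\nabla\chi\cdot u$ has mean zero. Thus there is an admissible field
\begin{equation}
[\chi u]=\chi u-z,\qquad z\in H_{0}^{1}(A),\qquad\|z\|_{H^{1}}\leq C\|u\|_{L^{2}(A)}.
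\label{eq:cutoff}
\end{equation}
In case (E), we take $z=0$. For fields that vanish on a closed circular cone with vertex at the center and half-angle at most $\pi/4$, we apply (J) in $A$ with the cone removed. Then $[\chi u]$ vanishes on the cone as well. The John constants of these sets are bounded, so $C$ does not depend on the angle. If $\chi$ varies in several disjoint shells, the correction is made in each of them separately.

By an \emph{arc} we mean the image of a closed segment under a diffeomorphism of $\R^{d}$.

\begin{lemma}
\label{lem:arcs}
Let $\Gamma$ be a finite union of arcs. If $u\in H^{1}(G)$ is admissible and it is a solution in $G\setminus\Gamma$, then it is a solution in $G$.
\end{lemma}

\begin{proof}
The arcs can be removed one at a time, so let $\Gamma$ be a single arc. It has zero capacity because $d\geq3$, and so it supports no nonzero distribution from $H_{\rm loc}^{-1}$. This settles case (E). In case (S), $\Delta u=\nabla p$ in $G\setminus\Gamma$ by (P). Every point of $\Gamma\cap G$ has a neighborhood $G^{\prime}\Subset G$ such that $G^{\prime}\setminus\Gamma$ is a finite union of Lipschitz domains, namely of diffeomorphic images of boxes. Hence $p\in L_{\rm loc}^{2}(G)$ by (P). Now $\Delta u-\nabla p\in H_{\rm loc}^{-1}(G)$ is supported on $\Gamma$, so it is zero.
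\end{proof}

\section{Two-level Correction}
\label{sec:two-level}

Given a constant field $e$, we look for a load with zero resultant whose potential makes $e$ shorter on the whole support of the load. For the Laplacian, this is impossible by the maximum principle. The load will be placed on several small spheres, with one vector as the coarse degree of freedom on each. The coarse basis functions are provided by Newton's theorem on spherical shells, whose classical proof applies to $\Phi$.

\begin{lemma}
\label{lem:newton}
If $\lambda$ is the uniform probability measure on $\partial B_{\rho}$, then $\Phi\ast\lambda$ is continuous in $\R^{d}$ and equals $\rho^{2-d}\Phi_{0}$ on $\overline{B}_{\rho}$.
\end{lemma}

\begin{proof}
Continuity holds because the kernel is weakly singular on the sphere. Let $\rho=1$ and $|x|<1$. For a unit vector $\omega$, let $\tau(\omega)$ be the distance from $x$ to the sphere in the direction $\omega$. The chord through $x$ in this direction makes the same angle $\gamma$ with the normal at both ends, and $\tau(\omega)+\tau(-\omega)=2\cos\gamma$. The surface element is $\tau^{d-1}d\omega/\cos\gamma$. Since $\Phi$ is even,
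\[
\int_{\partial B_{1}}\Phi(x-y)\,dS(y)=\int\Phi(\omega)\frac{\tau(\omega)}{\cos\gamma}\,d\omega=\int\Phi(\omega)\,d\omega.
\]
The general case follows by scaling.
\end{proof}

\begin{proposition}
\label{prop:two-level}
There exist a finite union $G_{0}\subset B_{1/4}$ of open balls, a number $\theta_{0}\in(0,1)$, and a family $\sigma_{e}\in C_{c}^{\infty}(G_{0})$, $|e|=1$, bounded in $C^{1}$, such that
\[
\int\sigma_{e}\,dx=0,\qquad|e+\Phi\ast\sigma_{e}|\leq\theta_{0}\quad\text{on }\overline{G}_{0}.
\]
\end{proposition}

\begin{proof}
Let $\mathcal{S}$ be the real linear span of the matrices $\Phi(x)$, $x\neq0$. First, we choose distinct points $z_{1},\ldots,z_{J}\in B_{1/8}$ so that the matrices $M_{j}-M_{1}$ span $\mathcal{S}$, where
\[
M_{j}=\sum_{l\neq j}\Phi(z_{j}-z_{l}).
\]
To do so, take a basis $\Phi(\xi_{1}),\ldots,\Phi(\xi_{k})$ of $\mathcal{S}$, one single point $z_{1}$, and $k$ pairs of points with differences $\xi_{1},\ldots,\xi_{k}$. As these $k+1$ groups are moved far apart, $M_{1}\rightarrow0$, while $M_{j}\rightarrow\Phi(\xi_{i})$ if $z_{j}$ belongs to the $i$th pair. All $M_{j}$ lie in $\mathcal{S}$, so the differences eventually span it. A dilation brings the points into $B_{1/8}$.

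Let $|e|=1$, and put $\ell(f)=\re e^{\ast}\Phi_{0}f$. By (\ref{eq:mean-positive}), $\ell(e)>0$. Suppose that $\re e^{\ast}Mf=0$ whenever $M\in\mathcal{S}$ and $\ell(f)=0$. Then each functional $f\mapsto\re e^{\ast}\Phi(x)f$ is a real multiple of $\ell$. A complex linear functional is determined by its real part, so this contradicts Assumption~\ref{assum:coupled}. Therefore, there are $j\neq1$ and $f$ such that
\[
\ell(f)=0,\qquad\re e^{\ast}(M_{j}-M_{1})f=-1.
\]
By compactness of the unit sphere, $f$ can be chosen bounded independently of $e$. Put $f_{j}=f$, $f_{1}=-f$, and $f_{l}=0$ otherwise, and let
\[
c_{i}=\re e^{\ast}\sum_{l\neq i}\Phi(z_{i}-z_{l})f_{l}.
\]
Since $\Phi$ is even, $\sum_{i}c_{i}=\re e^{\ast}\sum_{l}M_{l}f_{l}=-1$.

Next, let $\rho>0$ be small, $t=\rho^{d-2}\leq\rho$, and let $\lambda_{i}$ be the uniform probability measure on $\partial B(z_{i},\rho)$. Define
\[
g_{i}=f_{i}-t\Bigl(c_{i}+\frac{1}{J}\Bigr)\frac{e}{\ell(e)},\qquad\sigma=t\sum_{i}g_{i}\lambda_{i},\qquad U=\Phi\ast\sigma.
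\]
Then $\sum_{i}g_{i}=0$. By Lemma~\ref{lem:newton}, on the closed ball $\overline{B}(z_{i},\rho)$,
\[
\re e^{\ast}U=\ell(g_{i})+tc_{i}+O(t\rho)=-\frac{t}{J}+O(t\rho),
\]
uniformly in $e$. Fix $\rho<1/16$ so small that this is at most $-t/(2J)$. Since $U$ is bounded, there is $\delta>0$ such that, on all of these balls,
\[
|e+\delta U|^{2}=1+2\delta\re e^{\ast}U+\delta^{2}|U|^{2}\leq1-\frac{\delta t}{2J}.
\]

Finally, the fields $U$ lie in a bounded subset of a finite dimensional space of continuous functions, so they are equicontinuous on compact sets. Let $\sigma_{e}$ be the mollification of $\delta\sigma$ with a small radius $\varepsilon$, and let $G_{0}=\bigcup_{i}B(z_{i},\rho+2\varepsilon)$.
\end{proof}

\section{Hierarchy of Substructures}
\label{sec:hierarchy}

Fix numbers $\theta_{0}<\theta_{1}<\theta<1$. Let $s>0$ be a small mesh size. Until $s$ is fixed in Sec.~\ref{sec:multilevel}, the constants $C$ do not depend on it. Let $y_{1},\ldots,y_{N}$ be the points of $s\mathbb{Z}^{d}\cap G_{0}$, and define $r$, $\kappa$, and $\eta$ by
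\begin{equation}
Nr^{d-3/2}=1,\qquad\kappa=(r/s)^{1/2},\qquad r^{\eta}=\theta.
\label{eq:parameters}
\end{equation}
Since $Ns^{d}\rightarrow|G_{0}|$, we have $r^{1/2}\leq\kappa\rightarrow0$ as $s\rightarrow0$. Put $S_{i}x=y_{i}+rx$. We take $s$ so small that $r^{1/2}\leq\theta/2$ and the balls $S_{i}\overline{B}_{9}$ are disjoint and contained in $B_{1/3}$.

The \emph{substructures on level} $n\geq0$ are the $N^{n}$ balls
\[
Q=S_{Q}\overline{B}_{1},\qquad S_{Q}=S_{i_{1}}\circ\cdots\circ S_{i_{n}}.
\]
Levels are numbered from coarse to fine, and $n(Q)$ denotes the level of $Q$. Each substructure contains $N$ \emph{children} on the next level. The centers of different substructures on level $n\geq1$ are at least $sr^{n-1}/2$ apart. Let $K$ be the Cantor set of points that lie in a substructure on every level, and let $\mu$ be the probability measure on $K$ with $\mu(Q)=N^{-n(Q)}$. Then
\begin{equation}
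\mu(B(x,\rho))\leq C\rho^{d-3/2},\quad\forall x\in\R^{d},\ \rho>0.
\label{eq:frostman}
\end{equation}
Indeed, counting the substructures on level $1$ gives the bound $C\rho^{d}$ for $s\leq\rho\leq1$, and the bound $C/N=Cr^{d-3/2}$ for $r\leq\rho\leq s$. If $r^{n+1}\leq\rho\leq r^{n}$ with $n\geq1$, the ball meets at most one substructure on level $n$, and we rescale.

Corrections will be measured in the norm
\[
\|U\|_{\ast}=\sup_{x}\,(1+|x|)^{d-1}\|U\|_{C^{1/2}(B(x,1))}+\sum_{k=1}^{2}\sup_{|x|\geq8}|x|^{d-1+k}|\nabla^{k}U(x)|.
\]

\begin{lemma}
\label{lem:W}
If $s$ is small enough, then for every $e\in\C^{m}$ there is $b_{e}\in L^{\infty}(\mu)$ with $\int b_{e}\,d\mu=0$ such that $W_{e}=\Phi\ast(b_{e}\mu)$ satisfies
\[
\|W_{e}\|_{\ast}\leq C|e|,\qquad|e+W_{e}|\leq\theta_{1}|e|\quad\text{on }K.
\]
\end{lemma}

\begin{proof}
From (\ref{eq:frostman}),
\begin{equation}
\int_{|x-y|<\rho}\frac{d\mu(y)}{|x-y|^{d-2}}\leq C\rho^{1/2},\qquad\int_{|x-y|\geq\rho}\frac{d\mu(y)}{|x-y|^{d-1}}\leq C\rho^{-1/2}.
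\label{eq:tails}
\end{equation}
Splitting the integral at twice the distance between two points, we get
\begin{equation}
\|\Phi\ast(b\mu)\|_{C^{1/2}(\R^{d})}\leq C\|b\|_{L^{\infty}(\mu)}.
\label{eq:holder}
\end{equation}
By homogeneity, let $|e|=1$, and put $b_{e}=|G_{0}|(\sigma_{e}-\int\sigma_{e}\,d\mu)$. The bound on $\|W_{e}\|_{\ast}$ follows from (\ref{eq:holder}) and from the vanishing of the resultant. As $s\rightarrow0$, the measure $|G_{0}|\mu$ converges weakly to the Lebesgue measure on $G_{0}$. By (\ref{eq:tails}), $\Phi$ can be replaced by a continuous kernel with a uniformly small error. Hence $W_{e}\rightarrow\Phi\ast\sigma_{e}$ uniformly on $B_{1}$ and uniformly in $e$. The set $K$ lies within distance $r$ of $G_{0}$, so the last inequality follows from Proposition~\ref{prop:two-level}.
\end{proof}

From now on, $B=B_{10}$. Suppose that for each $Q$ on level $n$ we are given a field $U_{Q}$ that is smooth for $|x|>7$ and agrees there with a field admissible in $\R^{d}$. The \emph{level sum} of these fields is
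\[
v=\sum_{n(Q)=n}U_{Q}\circ S_{Q}^{-1}-h,
\]
where $h$ is the smooth solution in $B$ that makes $v=0$ on $\partial B$. The next lemma shows that different substructures on one level interact only weakly.

\begin{lemma}
\label{lem:level}
If $\|U_{Q}\|_{\ast}\leq\beta$ for all $Q$ on level $n$, then
\begin{equation}
|v(x)|\leq C\beta,\qquad|v(x)-v(y)|\leq C\beta r^{-n/2}|x-y|^{1/2},\quad\forall x,y\in\overline{B}.
\label{eq:level}
\end{equation}
If $n\geq1$, then also $\|v\|_{C^{1}(B\setminus B_{1})}\leq C\beta r^{n/2}$, and
\begin{equation}
|v-U_{Q}\circ S_{Q}^{-1}|\leq C\kappa\beta\quad\text{on }Q.
\label{eq:interaction}
\end{equation}
\end{lemma}

\begin{proof}
Let $R=s/(4r)$ and fix $x$. At most one $Q$ on level $n$ satisfies $|S_{Q}^{-1}x|<R$. For every other $Q$ and all $y\in Q$, the distance $|x-y|$ is within a factor of $2$ of $r^{n}|S_{Q}^{-1}x|$. Since $\mu(Q)=r^{n(d-3/2)}$, it follows from (\ref{eq:tails}) that
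\[
\sum_{|S_{Q}^{-1}x|\geq R}|S_{Q}^{-1}x|^{1-d}\leq Cr^{n/2}\int_{|x-y|\geq Rr^{n}/2}\frac{d\mu(y)}{|x-y|^{d-1}}\leq CR^{-1/2}\leq C\kappa.
\]
This proves (\ref{eq:level}) and (\ref{eq:interaction}) for $v+h$. On $\partial B$, and on all of $\overline{B}\setminus B_{1}$ if $n\geq1$, the derivatives of $v+h$ up to order two are bounded by $C\beta N^{n}r^{n(d-1)}=C\beta r^{n/2}$. By (R), $\|h\|_{C^{1}(B)}\leq C\beta r^{n/2}$, and all assertions follow.
\end{proof}

In particular, let $v_{n}$ be level sums with $\beta=\theta^{n}$. Then $\sum_{n}v_{n}$ converges uniformly and
\begin{equation}
\Bigl\|\sum_{n}v_{n}\Bigr\|_{C^{\eta}(\overline{B})}\leq C.
\label{eq:sum}
\end{equation}
To see this, use the first bound in (\ref{eq:level}) on the levels with $r^{n}<|x-y|$, and the second one on the remaining levels.

\section{Multilevel Correction and Its Bound}
\label{sec:multilevel}

Choose a point $x_{Q}\in K\cap Q$ in each substructure. The value at $x_{Q}$ is the coarse degree of freedom of $Q$. After the two-level correction has been applied on $Q$, the field is again nearly constant on each child, so the step can be repeated.

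\begin{algorithm}[Multilevel correction]
\label{alg:multilevel}
Given $f\in C^{\eta}(\overline{B})$, do the following for $n=1,2,\ldots$
\begin{enumerate}
\item For every $Q$ on level $n$, evaluate $e_{Q}=(f+v_{1}+\cdots+v_{n-1})(x_{Q})$.
\item Let $v_{n}$ be the level sum of the fields $W_{e_{Q}}$.
\end{enumerate}
The correction of $f$ is $v=\sum_{n\geq1}v_{n}$.
\end{algorithm}

\begin{lemma}
\label{lem:multilevel}
If $s$ is small enough, then $|e_{Q}|\leq C\theta^{n(Q)}\|f\|_{C^{\eta}}$. The correction $v$ is admissible in $B$, it is a solution in $B\setminus K$, and
\[
\|v\|_{C^{\eta}(\overline{B})}\leq C\|f\|_{C^{\eta}(\overline{B})},\qquad v=0\text{ on }\partial B,\qquad f+v=0\text{ on }K.
\]
\end{lemma}

\begin{proof}
Let $\|f\|_{C^{\eta}}=1$ and $\beta_{n}=\max_{n(Q)=n}|e_{Q}|$, so that $\beta_{1}\leq1$. Let $Q^{\prime}$ be a child of a substructure $Q$ on level $n$, and put $g=f+\sum_{k<n}v_{k}$. By (\ref{eq:interaction}),
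\[
e_{Q^{\prime}}=e_{Q}+W_{e_{Q}}(S_{Q}^{-1}x_{Q^{\prime}})+\bigl(g(x_{Q^{\prime}})-g(x_{Q})\bigr)+O(\kappa\beta_{n}).
\]
Since $S_{Q}^{-1}x_{Q^{\prime}}\in K$ and $|x_{Q^{\prime}}-x_{Q}|\leq2r^{n}$, Lemma~\ref{lem:W} and (\ref{eq:level}) give
\[
\beta_{n+1}\leq(\theta_{1}+C\kappa)\beta_{n}+2\theta^{n}+C\sum_{k<n}\beta_{k}r^{(n-k)/2}.
\]
Suppose that $\beta_{k}\leq M\theta^{k}$ for all $k\leq n$. Because $r^{1/2}\leq\min(\kappa,\theta/2)$, we obtain
\[
\beta_{n+1}\leq M\theta^{n}\left(\theta_{1}+C\kappa+2/M\right).
\]
Choose $M\geq1/\theta$ so large and $s$ so small that the last factor is at most $\theta$. By induction, $\beta_{n}\leq M\theta^{n}$ for all $n$.

The bound on $v$ now follows from (\ref{eq:sum}). Each $v_{n}$ is admissible in $B$ and is a solution in $B\setminus K$, and these properties pass to uniform limits. Finally, $(f+v)(x_{Q})=e_{Q}+O(\theta^{n(Q)})$, and every point of $K$ is a limit of points $x_{Q}$ with $n(Q)\rightarrow\infty$. Hence $f+v=0$ on $K$.
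\end{proof}

We now fix $s$, small enough also for the requirements at the beginning of the proof of Lemma~\ref{lem:domain}. From here on, constants may depend on $s$. Define
\[
\Pi=B_{6}\setminus\bigcup_{i}S_{i}\overline{B}_{1},\qquad\Pi^{+}=B_{7}\setminus\bigcup_{i}S_{i}\overline{B}_{1/2},
\]\[
\Pi_{\infty}=B\setminus\overline{B}_{1},\qquad\Sigma=B_{6}\setminus\overline{B}_{1}.
\]
The sets $\Pi_{Q}=S_{Q}\Pi$ and $\Pi_{\infty}$ form a locally finite cover of $B\setminus K$. The set $S_{Q}\Pi^{+}$ is covered by the sets belonging to $Q$, to its parent, and to its children. Here the index $\infty$ serves as the parent of the substructure on level $0$. On $S_{Q}\Pi^{+}$, the distance from $K$ is comparable to $r^{n(Q)}$.

Let $Y$ be the Banach space of admissible fields $u\in L^{2}(B)$ that vanish on $\partial B$ and have a finite norm
\[
\|u\|_{Y}=\|u\|_{H^{1}(\Pi_{\infty})}+\sup_{Q}\theta^{-n(Q)}\|u\circ S_{Q}\|_{H^{1}(\Pi)}.
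\]
A \emph{load} is a family $\nu=(\nu_{Q})$ of antilinear functionals on $H^{1}(\Sigma)$ such that $\|\nu\|=\sup_{Q}\theta^{-n(Q)}\|\nu_{Q}\|$ is finite. It acts on $\varphi\in\D(B\setminus K)$ by
\[
\langle\nu,\varphi\rangle=\sum_{Q}r^{n(Q)(d-2)}\nu_{Q}(\varphi\circ S_{Q}).
\]

\begin{proposition}
\label{prop:relaxed}
(a) There is a solution $u^{0}\in Y$ in $B\setminus K$ that is not identically zero on $\Sigma$.

(b) For every load $\nu$, there is $u\in Y$ such that $\|u\|_{Y}\leq C\|\nu\|$ and
\[
a(u,\varphi)=\langle\nu,\varphi\rangle,\quad\forall\varphi\in\D(B\setminus K).
\]
\end{proposition}

\begin{proof}
(a) Let $|e|=1$, and let $f$ be $\Phi\ast(e\mu)$ minus the solution in $B$ with the same boundary values. By (\ref{eq:holder}), $f\in C^{\eta}(\overline{B})$. Put $u^{0}=f+v$, where $v$ is the correction of $f$. This is a solution in $B\setminus K$ that lies in $C^{\eta}$ and vanishes on $K$. Therefore, $|u^{0}|\leq C\theta^{n(Q)}$ on $S_{Q}\Pi^{+}$. The required bound on $\Pi_{Q}$ follows from (R), and the bound on $\Pi_{\infty}$ from Lemma~\ref{lem:level}.

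Choose $\varphi\in\D(B_{2})$ equal to $e$ on $B_{1}$; it exists by (\ref{eq:cutoff}). The loads of the fields $W_{e_{Q}}$ have zero resultants, so $a(v,\varphi)=0$. Hence $a(u^{0},\varphi)=a(f,\varphi)=1$, and $u^{0}$ does not vanish identically on $B_{2}\setminus\overline{B}_{1}$.

(b) Let $\|\nu\|=1$. Regard $\nu_{Q}$ as an element of $H^{-1}(\R^{d})$ supported in $\overline{\Sigma}$, and put
\[
U_{Q}=\Phi\ast\bigl(\nu_{Q}-F(\nu_{Q})\mu\bigr).
\]
The load here has zero resultant. Let $\zeta\in C_{c}^{\infty}(B_{7}\setminus\overline{B}_{1/2})$ equal $1$ near $\overline{\Sigma}$. Then, using (\ref{eq:holder}),
\[
\|\zeta U_{Q}\|_{H^{1}}+\|(1-\zeta)U_{Q}\|_{\ast}\leq C\theta^{n(Q)}.
\]
Let $f$ be the sum over $n\geq0$ of the level sums of the fields $(1-\zeta)U_{Q}$. By (\ref{eq:sum}), $\|f\|_{C^{\eta}}\leq C$. With $v$ the correction of $f$, define
\[
u=f+v+\sum_{Q}(\zeta U_{Q})\circ S_{Q}^{-1}.
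\]
The terms of the last sum have disjoint supports. Thus $u-v$ is the sum, convergent in $L^{2}(B)$, of the level sums of the fields $U_{Q}$. It follows that $u$ is admissible and satisfies the equation.

As in part (a), $|f+v|\leq C\theta^{n(Q)}$ on $S_{Q}\Pi^{+}$. Only the terms of the last sum that belong to $Q$ and its children are nonzero there, so $\|u\circ S_{Q}\|_{L^{2}(\Pi^{+})}\leq C\theta^{n(Q)}$. Subtract from $u$ the rescaled fields $U_{Q^{\prime}}$ of these $N+1$ substructures. What remains is a solution in $S_{Q}\Pi^{+}$, and (R) gives $\|u\circ S_{Q}\|_{H^{1}(\Pi)}\leq C\theta^{n(Q)}$. The bound on $\Pi_{\infty}$ again follows from Lemma~\ref{lem:level}.
\end{proof}

\section{Construction of the Domain}
\label{sec:domain}

Proposition~\ref{prop:relaxed}(a) already shows nonuniqueness in $B\setminus K$, but this is not a chord-arc domain. We now join the substructures by a self-similar tree of stalks, which become thin as a parameter $T$ grows.

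\begin{lemma}
\label{lem:domain}
There exist a finite union $\Gamma$ of arcs and domains $\Omega_{T}\subset B\setminus K$, defined for all large $T$, with the following properties.
\begin{enumerate}
\item[(i)] $\Omega_{T}$ is the image of a ball under a bi-Lipschitz homeomorphism of $\R^{d}$. Its boundary contains $K$ and is smooth outside $K$.
\item[(ii)] $\Omega_{T}\cap S_{Q}B_{7}=S_{Q}(\Omega_{T}\cap B_{7})$ for every $Q$.
\item[(iii)] In the shell $1\leq|x|\leq7$, the complement of $\Omega_{T}$ is a closed circular cone with vertex $0$ and half-angle in $(0,\pi/4]$.
\item[(iv)] Every compact subset of $(\Pi\cup\Pi_{\infty})\setminus\Gamma$ lies in $\Omega_{T}$ for all large $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Nr^{d-1}=r^{1/2}$ is small, there are points $x_{1},\ldots,x_{N}$ on the hyperplane $\{x\cdot e_{d}=0\}$ such that the balls $\overline{B}(x_{i},9r)$ are disjoint and lie in $B_{1/4}$. Here $e_{d}$ is the vertical unit vector. We may also assume that $9r<1/6$. Let $H=\{x\cdot e_{d}\leq0\}$.

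Let $\vartheta_{t}$ be the gradient flow of $-x\cdot e_{d}$ on the unit sphere, extended to $\R^{d}$ as a map homogeneous of degree one. It is bi-Lipschitz, and it is a diffeomorphism away from $0$. For $t\geq0$, the set $\vartheta_{t}H\subset H$ is a circular cone, which shrinks to the downward ray as $t\rightarrow\infty$. We define a map $\psi=\psi_{4}\psi_{3}\psi_{2}\psi_{1}$ of $\R^{d}$, depending on $T$, in four steps.

The map $\psi_{1}$ squeezes $H$ near the points $x_{i}$ and for large $|x|$. Let $\tau_{1},\tau_{2}$ be smooth functions with values in $[0,1]$, such that $\tau_{1}=1$ on $[0,8]$, $\tau_{1}=0$ near $9$, $\tau_{2}=0$ near $1/4$, and $\tau_{2}=1$ on $[1/2,\infty)$. Put
\[
\psi_{1}(x)=
\begin{cases}
x_{i}+\vartheta_{T\tau_{1}(|x-x_{i}|/r)}(x-x_{i}), & |x-x_{i}|\leq9r,\\
\vartheta_{T\tau_{2}(|x|)}(x), & |x|\geq1/4,\\
x, & \text{otherwise.}
\end{cases}
\]
Then $\psi_{1}(H)\cap\overline{B}$ is contained in the union of the fixed compact set
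\[
Z=(H\cap\overline{B}_{1/2})\setminus\bigcup_{i}B(x_{i},8r)
\]
and of a set that approaches, as $T\rightarrow\infty$, the vertical lines through $0,x_{1},\ldots,x_{N}$.

The map $\psi_{2}$ moves $Z$ down. It is the flow, at time $9r$, of the vector field $-\zeta e_{d}$. Here $\zeta\in C_{c}^{\infty}(B_{3/4}\setminus\bigcup_{i}\overline{B}(x_{i},7r))$ equals $1$ on $B_{2/3}\setminus\bigcup_{i}B(x_{i},8r)$. This map preserves vertical lines, and it translates $Z$ by $-9re_{d}$.

The map $\psi_{3}$ contracts $\psi_{2}(Z)$. Choose a smooth strictly convex body $X\subset B_{3/4}\cap\{x\cdot e_{d}<-7r\}$ whose interior contains $\psi_{2}(Z)$, and an interior point $o$ of $X$. Let $\psi_{3}$ be the flow, at time $T$, of the vector field $\gamma(x)(o-x)$, where $\gamma$ is smooth, positive in the interior of $X$, and zero elsewhere. As $T\rightarrow\infty$, compact subsets of the interior of $X$ shrink to $o$. Each of the $N+1$ vertical lines meets $\partial X$ in at most two points. Let $\Gamma^{\prime}$ consist of the parts of these lines in $\overline{B}$ and of the segments that join the intersection points to $o$. Then $\psi_{3}\psi_{2}\psi_{1}(H)\cap\overline{B}$ lies in any given neighborhood of $\Gamma^{\prime}$ for large $T$.

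The map $\psi_{4}$ does not depend on $T$. It is a diffeomorphism supported in $B_{3/4}$ that equals $x\mapsto x-x_{i}+y_{i}$ on $\overline{B}(x_{i},7r)$ for each $i$. It exists by the isotopy extension theorem: shrink the balls, move them one at a time, and expand them again. Put $\Gamma=\psi_{4}(\Gamma^{\prime})$.

The map $\psi$ is bi-Lipschitz, it is a diffeomorphism away from the points $x_{i}$, and
\[
\psi=\vartheta_{T}\ \text{ outside }B_{3/4},\qquad\psi(x_{i}+rx)=S_{i}\vartheta_{T}(x)\ \text{ for }|x|\leq7.
\]
Put $\Psi_{0}=\vartheta_{T}$. Define $\Psi_{n+1}=\psi$ outside the balls $B(x_{i},r)$, and
\[
\Psi_{n+1}(x_{i}+rx)=S_{i}\Psi_{n}(x)\quad\text{for }|x|\leq7.
\]
The two definitions agree on their overlap, because $\Psi_{n}=\vartheta_{T}$ outside $B_{3/4}$. By induction, each $\Psi_{n}$ is a homeomorphism of $\R^{d}$. The local Lipschitz constants of $\Psi_{n}$ and $\Psi_{n}^{-1}$, and hence the global ones, are bounded by those of $\psi^{\pm1}$ and $\vartheta_{T}^{\pm1}$. Since $|\Psi_{n+1}-\Psi_{n}|\leq2r^{n}$, the limit $\Psi$ exists and is bi-Lipschitz. It is a diffeomorphism outside $\Psi^{-1}(K)$, which is the Cantor set generated by the maps $x\mapsto x_{i}+rx$ and lies in $\partial H$.

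Let $\Omega^{\prime}$ be a smooth convex domain obtained from the half ball $B\setminus H$ by rounding its edge within $\{|x|>9,\ x\cdot e_{d}<1\}$. Put $\Omega_{T}=\Psi(\Omega^{\prime})$. A bounded convex domain is the image of a ball under a bi-Lipschitz map of $\R^{d}$, which gives (i). Property (ii) holds because $\Psi(x_{i}+rx)=S_{i}\Psi(x)$ for $|x|\leq7$, and $H$ is invariant under the maps $x\mapsto x_{i}+rx$. Property (iii) holds because $\Psi=\vartheta_{T}$ outside $B_{3/4}$. We have $\Omega_{T}\cap\Pi=\Pi\setminus\psi(H)$, which gives (iv) in $\Pi$. Finally, $\vartheta_{-T}$ carries a compact subset of $\Pi_{\infty}\setminus\Gamma$ toward the upward ray, and so into $\Omega^{\prime}$. This gives (iv) in $\Pi_{\infty}$.
\end{proof}

\section{Nonuniqueness and Failure of the $L^{p}$ Bounds}
\label{sec:main}

Write $\Omega=\Omega_{T}$. Fields from $Y$ need not vanish on the stalks. We restore this constraint by energy projections on the substructures.

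\begin{algorithm}[Local projections]
\label{alg:projection}
Given $u\in Y$, define $Pu$ as follows.
\begin{enumerate}
\item Let $\chi$ be a smooth radial function equal to $1$ near $\overline{B}_{3}$ and supported in $B_{4}$. Using (\ref{eq:cutoff}), put $t_{Q}=[\chi\,(u\circ S_{Q})]\circ S_{Q}^{-1}$ and $t_{\infty}=u$. Split $u$ into the pieces
\[
u_{Q}=t_{Q}-\sum_{Q^{\prime}\text{ child of }Q}t_{Q^{\prime}}\in V(\Pi_{Q}),
\]
where $Q$ runs over all substructures and the index $\infty$.
\item For every such $Q$, solve the local problem
\[
p_{Q}\in V(\Pi_{Q}\cap\Omega):\quad a(p_{Q},\varphi)=a(u_{Q},\varphi),\quad\forall\varphi\in V(\Pi_{Q}\cap\Omega).
\]
\item Put $Pu=\sum_{Q}p_{Q}$.
\end{enumerate}
\end{algorithm}

\begin{lemma}
\label{lem:projection}
There are a constant $C$ independent of $T$ and numbers $\delta_{T}\rightarrow0$, as $T\rightarrow\infty$, with the following property. For every $u\in Y$, the field $Pu\in Y$ vanishes outside $\Omega$, and
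\[
\|Pu\|_{Y}\leq C\|u\|_{Y},\qquad\|u-Pu\|_{L^{2}(\Sigma)}\leq\delta_{T}\|u\|_{Y}.
\]
In addition, there is a load $\nu$ with $\|\nu\|\leq\delta_{T}\|u\|_{Y}$ such that
\[
a(u-Pu,\varphi)=\langle\nu,\varphi\rangle,\quad\forall\varphi\in\D(\Omega).
\]
\end{lemma}

\begin{proof}
Let $\|u\|_{Y}=1$. By Lemma~\ref{lem:domain}(ii), the local problems with $Q\neq\infty$ are all posed on $\Pi\cap\Omega$ after rescaling. Put $w=(u_{Q}-p_{Q})\circ S_{Q}$. By (\ref{eq:cutoff}) and coercivity, the $H^{1}$ norms of $u_{Q}\circ S_{Q}$, $p_{Q}\circ S_{Q}$, and $w$ are at most $C\theta^{n(Q)}$. In particular, the sums of the $u_{Q}$ and of the $p_{Q}$ converge in $L^{2}(B)$, and $\|Pu\|_{Y}\leq C$. Also,
\begin{equation}
w\in V(\Pi),\qquad a(w,\varphi)=0,\quad\forall\varphi\in V(\Pi\cap\Omega).
\label{eq:w}
\end{equation}

First, we claim that (\ref{eq:w}) implies
\begin{equation}
\|w\|_{L^{2}}\leq\varepsilon_{T}\|w\|_{H^{1}},\qquad\text{where }\varepsilon_{T}\rightarrow0.
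\label{eq:w-small}
\end{equation}
Otherwise, along a sequence $T\rightarrow\infty$, there are fields $w$ with unit $H^{1}$ norm that converge weakly to a nonzero limit in $V(\Pi)$. The limit is a solution in $\Pi\setminus\Gamma$ by Lemma~\ref{lem:domain}(iv), and hence in $\Pi$ by Lemma~\ref{lem:arcs}. Since $\D(\Pi)$ is dense in $V(\Pi)$, the limit is zero, a contradiction.

Next, consider the \emph{end shells} $B_{6}\setminus\overline{B}_{5}$ and $S_{i}(B_{2}\setminus\overline{B}_{1})$ of $\Pi$. They are contained in the shells $B_{6}\setminus\overline{B}_{4}$ and $S_{i}(B_{3}\setminus\overline{B}_{1})$. On these larger shells, $u_{Q}\circ S_{Q}=0$. So $w$ vanishes there outside $\Omega$, that is, on a cone. Let $\chi$ be a smooth function on $\overline{\Pi}$ that equals $1$ on the end shells, is radial on each larger shell, and vanishes near the rest of $\Pi$. Then $[\chi^{2}w]\in V(\Pi\cap\Omega)$. From (\ref{eq:w}) and (\ref{eq:cutoff}), $|a(w,\chi^{2}w)|\leq C\|w\|_{H^{1}}\|w\|_{L^{2}}$. Therefore,
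\[
c\|\nabla(\chi w)\|_{L^{2}}^{2}\leq|a(w,\chi^{2}w)|+C\|w\|_{H^{1}}\|w\|_{L^{2}}\leq C\varepsilon_{T}\theta^{2n(Q)}.
\]
Thus the $L^{2}$ norm of $\nabla w$ on the end shells is at most $C\varepsilon_{T}^{1/2}\theta^{n(Q)}$.

Now let $\varphi\in\D(\Omega)$ and $\widetilde{\varphi}=\varphi\circ S_{Q}$. Let $\chi^{\prime}\in C_{c}^{\infty}(\Pi)$ be radial on each end shell and equal to $1$ near the rest of $\Pi$. Then $[\chi^{\prime}\widetilde{\varphi}]\in V(\Pi\cap\Omega)$, and so
\[
a(w,\widetilde{\varphi})=a(w,\widetilde{\varphi}-[\chi^{\prime}\widetilde{\varphi}]).
\]
The right-hand side is a sum of integrals over the end shells. Each of them is an antilinear functional of $\varphi$, bounded by $C\varepsilon_{T}^{1/2}\theta^{n(Q)}$ times the $H^{1}$ norm of $\widetilde{\varphi}$ on that shell. Assign the functional on the outer shell to $Q$, and the functionals on the inner shells to the corresponding children. After rescaling, they extend to $H^{1}(\Sigma)$ by the Hahn--Banach theorem.

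The index $\infty$ is treated in the same way, with the single end shell $B_{2}\setminus\overline{B}_{1}$; no cutoff of $\varphi$ is needed at $\partial B$. Every substructure thus receives two functionals, and we let $\nu_{Q}$ be their sum. Then $\|\nu\|\leq C\varepsilon_{T}^{1/2}$. Finally, only two of the fields $u_{Q}-p_{Q}$ are nonzero on $\Sigma$, so the bound in $L^{2}(\Sigma)$ follows from (\ref{eq:w-small}).
\end{proof}

\begin{theorem}
\label{thm:main}
Let $d\geq3$, and let the system satisfy Assumption~\ref{assum:coupled}. Then there exist a domain $\Omega$, which is the image of a ball under a bi-Lipschitz homeomorphism of $\R^{d}$, an exponent $\eta>0$, and a solution $u$ in $\Omega$ such that
\[
u\in C^{\eta}(\overline{\Omega}),\qquad u=0\text{ on }\partial\Omega,\qquad u\not\equiv0.
\]
\end{theorem}

\begin{proof}
Start with $u^{0}$ from Proposition~\ref{prop:relaxed}(a). Given $u^{k}\in Y$, Lemma~\ref{lem:projection} and Proposition~\ref{prop:relaxed}(b) provide $u^{k+1}\in Y$ such that
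\[
\|u^{k+1}\|_{Y}\leq C\delta_{T}\|u^{k}\|_{Y},\qquad a(Pu^{k},\varphi)=a(u^{k}-u^{k+1},\varphi),\quad\forall\varphi\in\D(\Omega).
\]
Neither $u^{0}$ nor $C$ depends on $T$. For large $T$, the series $u=\sum_{k\geq0}Pu^{k}$ converges in $Y$. Its sum vanishes outside $\Omega$, and
\[
a(u,\varphi)=a(u^{0},\varphi)=0,\quad\forall\varphi\in\D(\Omega).
\]
Moreover, $\|u-u^{0}\|_{L^{2}(\Sigma)}\leq C\delta_{T}$. Fix $T$ so large that this is less than $\|u^{0}\|_{L^{2}(\Sigma)}$. Then $u$ is not identically zero on $\Sigma$.

By (R), $u$ is of class $C^{2}$ up to $\partial\Omega\setminus K$, and it vanishes there. Apply (R) to $u\circ S_{Q}$, with $G^{\prime}=\Pi$ and $G=\Pi^{+}$. By Lemma~\ref{lem:domain}(ii), the constant is the same for all $Q$. Hence $|u|+r^{n}|\nabla u|\leq C\theta^{n}$ on $\Pi_{Q}$, where $n=n(Q)$. Since $\theta=r^{\eta}$, the extension of $u$ by zero is locally Lipschitz outside $K$, with
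\[
|u(x)|\leq C\operatorname{dist}(x,K)^{\eta},\qquad|\nabla u(x)|\leq C\operatorname{dist}(x,K)^{\eta-1}.
\]
Therefore, $u\in C^{\eta}(\R^{d})$ and $u=0$ on $K$.
\end{proof}

Let $\mathcal{N}u$ denote the nontangential maximal function of $u$. Theorem~\ref{thm:main} excludes uniqueness in each of the classes $\mathcal{N}u\in L^{p}(\partial\Omega)$. One could still hope that the variational solutions (\ref{eq:variational}) satisfy
\begin{equation}
\|\mathcal{N}u_{f}\|_{L^{p}(\partial\Omega)}\leq C\|f\|_{L^{p}(\partial\Omega)},\quad\forall f\in\D(\R^{d}),
\label{eq:Lp}
\end{equation}
for some $p$. We show by duality that they do not.

\begin{theorem}
\label{thm:Lp}
On the domain constructed in Theorem~\ref{thm:main}, there are $f_{k}\in\D(\R^{d})$ with $|f_{k}|\leq1$ and a compact subset of $\Omega$ on which $\sup|u_{f_{k}}|\rightarrow\infty$. In particular, (\ref{eq:Lp}) fails for every $1\leq p\leq\infty$.
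\end{theorem}

\begin{proof}
Let $u$ be the solution from Theorem~\ref{thm:main}. Choose $g\in C_{c}^{\infty}(\Omega\cap\Sigma)$ with $\int g^{\ast}u\neq0$, and solve the adjoint problem
\[
z\in V(\Omega):\quad a(\varphi,z)=\int g^{\ast}\varphi,\quad\forall\varphi\in V(\Omega).
\]
If $f\in\D(B_{1})$, then $\int g^{\ast}u_{f}=a(u_{f}-f,z)=-a(f,z)$. So it is enough to obtain a contradiction from the assumption that
\begin{equation}
|a(f,z)|\leq C\sup|f|,\quad\forall f\in\D(B_{1}).
\label{eq:bounded}
\end{equation}

Consider admissible fields $y\in H^{1}(\Pi^{+})$ that vanish outside $\Omega$ and solve the adjoint system in $\Omega\cap\Pi^{+}$. Put
\[
\tau(y)=\sup\{|a(f,y)|:f\in\D(\Pi),\ |f|\leq1\}.
\]
For every $\delta>0$, there is $C_{\delta}$ such that all these fields satisfy
\begin{equation}
\|y\|_{H^{1}(\Pi)}\leq C_{\delta}\tau(y)+\delta\|y\|_{H^{1}(\Pi^{+})}.
\label{eq:interpolation}
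\end{equation}
Otherwise, there is a sequence with $\|y_{k}\|_{H^{1}(\Pi^{+})}=1$, $\|y_{k}\|_{H^{1}(\Pi)}\geq\delta$, and $\tau(y_{k})\rightarrow0$. By (R), a subsequence converges in $H^{1}(\Pi)$. The limit solves the adjoint system in all of the connected set $\Pi$, so it is analytic there. It vanishes on a cone with nonempty interior. Hence it is zero, which is impossible.

Now define
\[
z_{Q}=r^{n(Q)(d-2)}z\circ S_{Q},\qquad E_{n}=\sum_{n(Q)=n}\|z_{Q}\|_{H^{1}(\Pi)}.
\]
Since $z\in H^{1}$, we have $E_{n}\leq C\Lambda^{n}$ for some $\Lambda\geq1$. On a level $n\geq1$, the sets $\Pi_{Q}$ are disjoint subsets of $B_{1}$, so (\ref{eq:bounded}) gives $\sum_{n(Q)=n}\tau(z_{Q})\leq C$. Summing (\ref{eq:interpolation}) over the level, we get
\[
E_{n}\leq CC_{\delta}+C\delta(E_{n-1}+E_{n}+E_{n+1}),\quad n\geq1.
\]
Multiply this by $(2\Lambda)^{-|n-k|}$ and sum over $n$. All sums are finite. If $C\delta(1+4\Lambda)\leq1/2$, the last term can be absorbed, and we conclude that $E_{k}$ is bounded independently of $k$.

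Finally, fix $n\geq1$. Using (\ref{eq:cutoff}) with the cone removed, cut off $u$ in the shells $S_{Q}(B_{4}\setminus\overline{B}_{3})$, $n(Q)=n$, so that it becomes zero in the balls $S_{Q}B_{3}$. Call the result $\widetilde{u}\in V(\Omega)$. In the same way, cut off $z$ in the shells $S_{Q}(B_{6}\setminus\overline{B}_{5})$ to get $\widetilde{z}\in V(\Omega)$. The support of $\widetilde{z}$ avoids $K$, and $\widetilde{u}=u$ on it. Integration by parts gives $a(\widetilde{u},\widetilde{z})=a(u,\widetilde{z})=0$. Consequently,
\[
\Bigl|\int g^{\ast}u\Bigr|=|a(\widetilde{u},z)|=|a(\widetilde{u},z-\widetilde{z})|\leq C\theta^{n}E_{n},
\]
because the last integrand is supported in the shells $S_{Q}(\overline{B}_{6}\setminus B_{3})$. The right-hand side tends to zero as $n\rightarrow\infty$, which contradicts the choice of $g$.
\end{proof}

\begin{remark}
The image of a ball under a bi-Lipschitz homeomorphism of $\R^{d}$ is a chord-arc domain, and so is its exterior. Thus Theorems~\ref{thm:main} and~\ref{thm:Lp} apply to the class of two-sided chord-arc domains.
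\end{remark}

\section{Examples}
\label{sec:examples}

It remains to verify Assumption~\ref{assum:coupled}. In case (E), it can fail only if some combination of the equations is a real scalar equation for some combination of the unknowns.

\begin{lemma}
\label{lem:symbol}
If Assumption~\ref{assum:coupled} fails in case (E), then there are nonzero $v,e\in\C^{m}$ and a real quadratic form $q$ such that
\begin{equation}
v^{\ast}L(\xi)=q(\xi)e^{\ast},\quad\forall\xi\in\R^{d}.
\label{eq:scalar}
\end{equation}
\end{lemma}

\begin{proof}
Let $e^{\ast}\Phi=\gamma v^{\ast}$, where $\gamma$ is real and $v^{\ast}=e^{\ast}\Phi_{0}$. By (\ref{eq:mean-positive}), $v\neq0$. The function $\gamma$ is even, so $\widehat{\gamma}$ is real. The Fourier transform gives $e^{\ast}=\widehat{\gamma}(\xi)v^{\ast}L(\xi)$ for $\xi\neq0$. Hence (\ref{eq:scalar}) holds with $q=1/\widehat{\gamma}$, and $q$ is a quadratic form because the entries of $L$ are.
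\end{proof}

\begin{corollary}
\label{cor:examples}
The conclusions of Theorems~\ref{thm:main} and~\ref{thm:Lp} hold in every dimension $d\geq3$ for
\begin{enumerate}
\item[(a)] the Stokes system;
\item[(b)] the Lam\'{e} system $\Delta u+\alpha\nabla\dv u=0$ with $\alpha>-1$, $\alpha\neq0$, and thus for every homogeneous isotropic elastic material;
\item[(c)] every scalar equation in case (E) that is not a constant multiple of an equation with real coefficients.
\end{enumerate}
In (a) and (b), the solutions and the data can be taken real.
\end{corollary}

\begin{proof}
If $v\neq0$, then the vectors $\omega\omega^{\ast}v$, with $\omega\in\R^{d}$ and $|\omega|=1$, are not all multiples of $v$. For the Stokes system, $\Phi(\omega)$ is a multiple of $I+(d-2)\omega\omega^{\ast}$ and $\Phi_{0}$ is a multiple of $I$, so Assumption~\ref{assum:coupled} holds. For the Lam\'{e} system, $L(\omega)=I+\alpha\omega\omega^{\ast}$. Averaging (\ref{eq:scalar}) over the sphere would show that $e$ is a multiple of $v$, and then so is every $\alpha\omega\omega^{\ast}v$. Hence (b) follows from Lemma~\ref{lem:symbol}. Part (c) is Lemma~\ref{lem:symbol} with $m=1$. If the coefficients are real, we pass to the real or the imaginary part.
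\end{proof}

\begin{corollary}
\label{cor:dichotomy}
Let $d\geq3$, and let $L(\xi)=L(\xi)^{\ast}$ in case (E). Then the following are equivalent.
\begin{enumerate}
\item[(a)] There is an invertible constant matrix $M$ such that $M^{\ast}L(\xi)M$ is diagonal for all $\xi$.
\item[(b)] On every bounded chord-arc domain, a solution that is continuous up to the boundary and vanishes there is zero.
\item[(c)] On every bounded chord-arc domain, (\ref{eq:Lp}) holds for some $p\in(1,\infty]$.
\end{enumerate}
\end{corollary}

\begin{proof}
If (a) holds, the components of $M^{-1}u$ solve real scalar elliptic equations. The maximum principle then gives (b), and also (c) with $p=\infty$. By \cite{DJ,Semmes} and linear changes of variables, (\ref{eq:Lp}) holds for all large finite $p$ as well.

Conversely, suppose that Assumption~\ref{assum:coupled} fails, and take $v$ and $e$ from (\ref{eq:scalar}). Since $v^{\ast}L(\xi)v\neq0$ for $\xi\neq0$, we have $e^{\ast}v\neq0$, and so $\C^{m}=\C v\oplus e^{\perp}$. If $f\in e^{\perp}$, then $v^{\ast}L(\xi)f=0$, and by self-adjointness also $f^{\ast}L(\xi)v=0$. In a basis adapted to this decomposition, the system therefore splits into a scalar equation and a self-adjoint system of size $m-1$. Repeat this step as long as possible. If (a) is false, the process stops at a block that satisfies Assumption~\ref{assum:coupled}. Apply Theorems~\ref{thm:main} and~\ref{thm:Lp} to that block, and set the other components to zero. Both solutions and variational solutions depend only on the symbol, so (b) and (c) are false.
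\end{proof}

\begin{remark}
Several questions are not decided here. The proof needs $d\geq3$, because arcs in the plane have positive capacity. The domain depends on the system, and we have not estimated its bi-Lipschitz constant or the exponent $\eta$. The result says nothing about the maximum principle on Lipschitz graph domains for $d\geq4$. Finally, systems that are not self-adjoint and violate Assumption~\ref{assum:coupled} are not classified.
\end{remark}

\end{document}
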